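\documentclass[11pt,a4paper,reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true,citecolor=black]{hyperref}

\title[Rickman rugs and stable extension]{Rickman rugs and stable extension of bilipschitz and quasisymmetric maps}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\W}{\mathbb{W}}
\newcommand{\He}{\mathbb{H}}
\newcommand{\calQ}{\mathcal{Q}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\diam}{\operatorname{diam}}
\newcommand{\id}{\operatorname{id}}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thm}[equation]{Theorem}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{question}{Question}
\theoremstyle{definition}
\newtheorem{definition}[equation]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[equation]{Remark}

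\begin{document}

\begin{abstract}
This paper is about extending maps $f \colon E \to \He^{n}$, where $E$ is an arbitrary subset of the Heisenberg group $\He^{n}$. The main theorem provides a dimension $N = N(n)$ such that every bilipschitz $f$ extends to a bilipschitz homeomorphism of $\He^{N}$, and such that $f$ extends to a quasiconformal homeomorphism of $\He^{N}$ if and only if $f$ is power quasisymmetric. The second statement is also proved in Euclidean spaces, where it settles the stable form of a problem of V\"ais\"al\"a.

The method shows that for $n \geq 2$, a quasiconformal map of $\He^{n}$ can send the vertical axis onto a horizontal line. It also shows that every Rickman rug can be flattened in a larger Heisenberg group. The extra dimensions are needed for some rugs, but not for the intrinsic bilipschitz graphs in Orponen's corona decomposition.
\end{abstract}

\maketitle
\tableofcontents

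\section{Introduction}

The aim of this paper is to prove that a bilipschitz map between two subsets of a Heisenberg group is always the restriction of a bilipschitz homeomorphism of a larger Heisenberg group, and to prove the corresponding result for quasisymmetric maps. The latter appears to be new even in Euclidean spaces. I start by describing where the problem comes from, and why the classical argument does not solve it.

In $\R^{n}$, a Lipschitz graph is flattened by a shear. A general bilipschitz map $f \colon E \to \R^{n}$, $E \subset \R^{n}$, need not extend to a homeomorphism of $\R^{n}$, since its image can be knotted or wild. However, a trick of Klee \cite{Kl} extends it to $\R^{2n}$. Extend $f$ and $f^{-1}$ to Lipschitz maps $\bar{f},\bar{g} \colon \R^{n} \to \R^{n}$, and compose the shears
\begin{displaymath} (u,v) \mapsto (u,v + \bar{f}(u)) \quad \text{and} \quad (u,v) \mapsto (u - \bar{g}(v),v). \end{displaymath}
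The result takes $(u,0)$ to $(0,f(u))$ for $u \in E$. So, at the price of extra dimensions, the metric of a set determines its position in space. Extension theorems of this kind are a standard tool in quantitative rectifiability, see \cite[\S 17]{DS}.

For quasisymmetric maps the trick fails, because the shears are not quasiconformal. Quasiconformal homeomorphisms of the whole space $\R^{n}$ extend to $\R^{n + 1}$, by a theorem of Tukia and V\"ais\"al\"a \cite{TV} which completed work of Beurling, Ahlfors, and Carleson. V\"ais\"al\"a \cite{Va} asked for a quasisymmetric counterpart of Klee's theorem for subsets. Trotsenko and V\"ais\"al\"a \cite{TrV} found an obstruction: on sparse sets, the distortion of a quasisymmetric map need not be bounded by a power function, and then no extension exists in any dimension. Vellis \cite{Ve} proved an extension theorem for subsets of the real line. I am not aware of a positive result for general subsets of $\R^{n}$.

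In Heisenberg groups, already the bilipschitz problem needs a new argument. Shears by arbitrary Lipschitz functions do not preserve horizontal directions. One cannot pass to the Euclidean theorem either, since $\He^{n}$ has no bilipschitz embedding in any $\R^{N}$, see \cite{Se}. The problem is raised naturally by the work of Orponen \cite{Or} on \emph{Rickman rugs}. These are the bilipschitz images in $\He = \He^{1}$ of the vertical plane $\W = \{(0,y,t) : y,t \in \R\}$. He proved that they have corona decompositions by \emph{intrinsic bilipschitz graphs}, and suggested such graphs as substitutes for Euclidean Lipschitz graphs. One then wants to know if the graphs, or the rugs, can be flattened by a homeomorphism of the ambient space.

\subsection{Stable extension} An injective map $f$ between metric spaces is called \emph{$(A,\alpha)$-quasisymmetric}, where $A,\alpha \geq 1$, if
\begin{equation}\label{qs} \frac{d(f(x),f(y))}{d(f(x),f(z))} \leq A\max\{\sigma^{\alpha},\sigma^{1/\alpha}\}, \qquad \sigma := \frac{d(x,y)}{d(x,z)}, \end{equation}
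whenever $y,z \neq x$. It is \emph{power quasisymmetric} if this holds for some $A,\alpha$. On a connected, or just uniformly perfect, set, every quasisymmetric map is power quasisymmetric \cite[Theorem 11.3]{He}. Here is the main result, in which $\He^{n}$ is viewed as a subgroup of $\He^{N}$ in the usual way.

\begin{thm}\label{main} For every $n \geq 1$ there exists $N \lesssim n^{2}$ with the following property. Let $E \subset \He^{n}$ be arbitrary, and let $f \colon E \to \He^{n}$.
\begin{itemize}
\item[(a)] If $f$ is $L$-bilipschitz, then $f$ extends to an $L'$-bilipschitz homeomorphism of $\He^{N}$, where $L' = L'(L,n)$.
\item[(b)] The map $f$ extends to a quasiconformal homeomorphism of $\He^{N}$ if and only if it is power quasisymmetric. If $f$ is $(A,\alpha)$-quasisymmetric, the dilatation of the extension is bounded in terms of $A,\alpha,n$.
\end{itemize}
\end{thm}

Note that $N$ does not depend on the distortion of $f$. The case $E = \He^{n}$ of (b) says that every quasiconformal homeomorphism of $\He^{n}$ extends to $\He^{N}$, which is a stable Heisenberg version of the Tukia--V\"ais\"al\"a theorem. The same proof shows that the obstruction of \cite{TrV} is the only one in Euclidean spaces:

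\begin{thm}\label{euclid} Let $E \subset \R^{n}$ and $N := 8n(n + 1)$. A map $f \colon E \to \R^{n}$ extends to a quasiconformal homeomorphism of $\R^{N}$ if and only if it is power quasisymmetric. The dilatation of the extension is bounded in terms of $n$ and the constants in \eqref{qs}. \end{thm}

\subsection{The vertical axis and Rickman rugs} Heinonen and Semmes \cite{HS} asked if a quasiconformal map of $\He$ can send the vertical axis, which has Hausdorff dimension $2$, to a rectifiable curve. Theorem \ref{main} gives a positive answer in high dimensions. In fact, the method covers all the higher Heisenberg groups:

\begin{thm}\label{axis} For $n \geq 2$, there is a quasiconformal homeomorphism of $\He^{n}$ which maps the vertical axis onto a horizontal line. \end{thm}

By Theorem \ref{main}(a), every Rickman rug is the image of $\W$ under a bilipschitz homeomorphism of a fixed group $\He^{N}$. The next result describes what happens inside $\He$. Identify $\W$ with $\R^{2}$, and write $d_{\mathrm{par}}((y,t),(y',t')) := \max\{|y - y'|,|t - t'|^{1/2}\}$. Consider functions $\tau \colon \W \to \R$ satisfying
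\begin{equation}\label{tau} |\partial_{y}\tau(w) - \partial_{y}\tau(w')| \leq L\,d_{\mathrm{par}}(w,w') \quad \text{and} \quad \frac{1}{L} \leq \frac{|\tau(y,t) - \tau(y,t')|}{|t - t'|} \leq L \end{equation}
for all $w,w' \in \W$, $y \in \R$, and $t \neq t'$. It is shown in \cite[Section 7]{Or} that the map
\begin{displaymath} \Psi_{\tau}(y,t) := (0,y,\tau(y,t)) \cdot (\partial_{y}\tau(y,t),0,0) \end{displaymath}
is bilipschitz, with a constant depending only on $L$, and that its image is an intrinsic Lipschitz graph. Up to rotations, all the graphs in the corona decomposition of \cite{Or} have this form.

\begin{thm}\label{rugs} In the first Heisenberg group, the following hold.
\begin{itemize}
\item[(a)] If $\tau$ satisfies \eqref{tau}, then $\Psi_{\tau}$ extends to a bilipschitz homeomorphism of $\He$, with a constant depending only on $L$.
\item[(b)] There is a bilipschitz map $\W \to \He$ which does not extend to any homeomorphism of $\He$.
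\end{itemize}
\end{thm}

Consequently, Rickman rugs have corona decompositions by images of $\W$ under global bilipschitz maps of $\He$, even though they need not be such images themselves.

The paper leaves two natural problems open. The second one is the original question of Heinonen and Semmes, which I have not been able to settle.

\begin{question} What is the smallest possible $N$ in Theorems \ref{main} and \ref{euclid}? \end{question}

\begin{question} Is Theorem \ref{axis} true for $n = 1$? \end{question}

\subsection{Outline of the paper} Section \ref{s:prelim} collects notation and standard facts. By compactness, it suffices to treat finite sets with uniform bounds, and all the constructions are made for finite sets.

Section \ref{s:gluing} extends a motion of a finite set to a contact flow, by gluing infinitesimal similarities with a Whitney partition of unity. The idea of extending a motion through its velocity field is not new: see Sullivan and Thurston \cite{ST} in the plane. Quasiconformal flows in Heisenberg groups are due to Kor\'anyi and Reimann \cite{KR}.

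Section \ref{s:slow} contains the replacement for Klee's trick. Given two embeddings $g$ and $h$, consider the motion $(g,e^{s}h)$, $s \in \R$. After rescaling, it runs from $(g,0)$ to $(0,h)$. At each location and scale, the motion is nearly a translation while $g$ dominates, and nearly a dilation while $h$ dominates. So, distortion is only produced along the front between the two regimes. The danger is that a trajectory of the ambient flow might travel with the front forever. This cannot happen if the ratio of the two metrics varies slowly, because then the front outruns every trajectory.

Section \ref{s:reduction} reduces Theorems \ref{main} and \ref{euclid} to joining any two embeddings by a chain of such \emph{slow pairs}, in a space of fixed dimension. The chain is built in Section \ref{s:chains}, by a weighted variant of Assouad's construction \cite{As}. Theorems \ref{axis} and \ref{rugs} are proved in Sections \ref{s:axis} and \ref{s:rugs}.

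\section{Preliminaries}\label{s:prelim}

\subsection{Heisenberg groups} For $n \geq 0$, the group $\He^{n}$ is $\R^{2n} \times \R$ with the product
\begin{displaymath} (z,t) \cdot (z',t') = (z + z',t + t' + \tfrac{1}{2}\omega(z,z')), \end{displaymath}
where $z = (\xi,\eta) \in \R^{n} \times \R^{n}$ and $\omega(z,z') = \xi \cdot \eta' - \eta \cdot \xi'$. Thus $\He^{0}$ is the vertical axis. We write $t(p)$ for the last coordinate of $p$, and $\delta_{r}(z,t) := (rz,r^{2}t)$. Distances and closed balls $B(p,r)$ refer to the metric
\begin{displaymath} d(p,q) := \|q^{-1} \cdot p\|, \qquad \|(z,t)\| := \max\{|z|,\sqrt{|t|}\}. \end{displaymath}
The Carnot--Carath\'eodory metric $d_{cc}$ is geodesic, and bilipschitz equivalent to $d$. We identify $\R^{n}$ with the subgroup $\{(\xi,0,0)\}$. The inclusions $\R^{n} \subset \He^{n} \subset \He^{N}$ are isometric.

\subsection{Contact Hamiltonians} For $w \in \R^{2N}$, let $\partial_{w}$ be the left invariant horizontal vector field $(w,\tfrac{1}{2}\omega(z,w))$ on $\He^{N}$. The notation $\nabla^{j}H$ refers to all the $j$-fold horizontal derivatives of $H$ along the coordinate vectors. A \emph{contactomorphism} is a smooth diffeomorphism $F$ which preserves horizontal vectors. The induced linear map of $\R^{2N}$ is denoted $D_{h}F(q)$.

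A smooth function $H \colon \He^{N} \to \R$ determines the vector field
\begin{displaymath} V_{H} := \partial_{v} + H\partial_{t}, \qquad \text{where } v = v_{H}(p) \text{ satisfies } \omega(v,w) = \partial_{w}H(p) \text{ for all } w. \end{displaymath}
The flows of these fields consist of contactomorphisms \cite{KR}. A \emph{similarity Hamiltonian} is a polynomial
\begin{displaymath} P(z,t) = c + \omega(w,z) + \tfrac{1}{2}\omega(Uz,z) + 2at, \end{displaymath}
where $U$ is skew-symmetric and $\omega(Uz,z') = -\omega(z,Uz')$. The four terms generate vertical translations, left translations, rotations, and dilations. We have $v_{P} = w + Uz + az$, and the time $s$ map of $V_{P}$ multiplies all distances by $e^{as}$. We call $a$ the \emph{rate} of $P$. Similarity Hamiltonians form a finite-dimensional space which is invariant under left translations and dilations. Hence
\begin{equation}\label{poly} \sup_{B(p,r)} |\nabla^{j}P| \lesssim_{N} r^{-j}\sup_{B(p,r)} |P|, \qquad j \in \{1,2\}. \end{equation}

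\subsection{Adapted homeomorphisms} A $K$-quasiconformal homeomorphism of $\He^{N}$, $N \geq 1$, is $(A,\alpha)$-quasisymmetric with constants depending only on $K$ and $N$, see \cite{KR,HK} and \cite[Theorem 11.3]{He}. This applies to contactomorphisms satisfying $\|D_{h}F\|\|(D_{h}F)^{-1}\| \leq K$ everywhere. The same is true in $\R^{N}$, $N \geq 2$. In particular, the ``only if'' parts of Theorems \ref{main}(b) and \ref{euclid} are known. Conversely, quasisymmetric homeomorphisms are quasiconformal.

To get bilipschitz extensions, we will also keep track of the size of the derivative.

\begin{definition} Let $\emptyset \neq Y \subset \He^{N}$. A homeomorphism $F$ of $\He^{N}$ is \emph{$K$-adapted to $Y$} if it is $(K,K)$-quasisymmetric, and for all $q \notin \overline{Y}$, the lower and upper limits of $d_{cc}(F(p),F(q))/d_{cc}(p,q)$, as $p \to q$, lie between $K^{-1}$ and $K$ times
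\begin{displaymath} \frac{\dist(F(q),F(Y))}{\dist(q,Y)}. \end{displaymath}
\end{definition}

If $F$ is adapted to $Y$ and $G$ is adapted to $F(Y)$, then $F^{-1}$ is adapted to $F(Y)$ and $G \circ F$ is adapted to $Y$, with controlled constants.

\begin{lemma}\label{compact} Let $F_{j}$ be $(K,K)$-quasisymmetric homeomorphisms of $\He^{N}$ or $\R^{N}$. Assume that $p_{j},p_{j}'$ converge to distinct points, and that so do $F_{j}(p_{j}),F_{j}(p_{j}')$. Then a subsequence of $(F_{j})$ converges locally uniformly to a $(K,K)$-quasisymmetric homeomorphism $F$. If $F_{j}$ is $K$-adapted to $Y_{j}$ and $\dist(\cdot,Y_{j}) \to \dist(\cdot,Y)$, then $F$ is $K$-adapted to $Y$. \end{lemma}

\begin{proof} The first claim is the Arzel\`a--Ascoli theorem, applied to $F_{j}$ and $F_{j}^{-1}$. For the second one, note that the ratios of distances in the definition converge locally uniformly outside $\overline{Y}$. Integrating along short geodesics turns the pointwise bounds into local Lipschitz bounds for $F_{j}$ and $F_{j}^{-1}$, and these pass to the limit. \end{proof}

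\section{Gluing infinitesimal similarities}\label{s:gluing}

Let $X$ be a finite set, and let $p_{x} \colon [s_{0},s_{1}] \to \He^{N}$, $x \in X$, be smooth paths with $p_{x}(s) \neq p_{y}(s)$ for $x \neq y$. Write $Y_{s} := \{p_{x}(s) : x \in X\}$. Suppose that for every $x \in X$, $r > 0$, and $s \in [s_{0},s_{1}]$, we are given a similarity Hamiltonian $P_{x,r,s}$ with rate $a(x,r,s)$, and a number $\kappa(x,r,s) \geq 0$, subject to the following conditions.
\begin{itemize}
\item[(G1)] The field of $P_{x,r,s}$ takes the value $\dot{p}_{x}(s)$ at $p_{x}(s)$.
\item[(G2)] If $d(p_{x}(s),p_{y}(s)) \leq 10r$ and $r/20 \leq r' \leq r$, then
\begin{displaymath} |P_{x,r,s} - P_{y,r',s}| \leq \kappa(x,r,s)r^{2} \qquad \text{on } B(p_{x}(s),r). \end{displaymath}
\item[(G3)] The coefficients of $P_{x,r,s}$ are Borel functions of $s$. They and $\kappa$ are bounded. There is $r_{0} > 0$ such that $P_{x,r,s} = P_{x,r_{0},s}$ for $r \leq r_{0}$.
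\end{itemize}
Condition (G3) is qualitative: its constants will not enter the estimates.

\begin{proposition}\label{gluing} There is a flow of contactomorphisms $F_{s}$, $s \in [s_{0},s_{1}]$, with $F_{s_{0}} = \id$ and $F_{s}(p_{x}(s_{0})) = p_{x}(s)$, which has the following property. Let $q \notin Y_{s_{0}}$, write $r(s) := \dist(F_{s}(q),Y_{s})$, and let $p_{x(s)}(s)$ be a point of $Y_{s}$ nearest to $F_{s}(q)$. Then, for all $w \neq 0$ and almost all $s$,
\begin{equation}\label{rates} \big|\partial_{s}\log |D_{h}F_{s}(q)w| - a\big| + \big|\partial_{s}\log r(s) - a\big| \lesssim_{N} \kappa, \end{equation}
where $a$ and $\kappa$ are evaluated at $(x(s),r(s),s)$. \end{proposition}

\begin{proof} Fix a smooth function $\chi$ with $\mathbf{1}_{B(0,1)} \leq \chi \leq \mathbf{1}_{B(0,2)}$. For every dyadic number $\varrho$, fix a maximal $\varrho$-separated subset of $\He^{N}$. For $c$ in this subset, put $\chi_{c,\varrho}(p) := \chi(\delta_{1/\varrho}(c^{-1} \cdot p))$. Call $(c,\varrho)$ \emph{active} at time $s$ if $4\varrho \leq \dist(c,Y_{s}) \leq 11\varrho$.

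Let $p \notin Y_{s}$ and $r := \dist(p,Y_{s})$. Choosing $5\varrho \leq r < 10\varrho$, we find an active pair with $\chi_{c,\varrho}(p) = 1$. Every active pair with $p \in B(c,2\varrho)$ satisfies $r/13 \leq \varrho \leq r/2$, so there are $\lesssim 1$ of them. Dividing the active functions by their sum gives a partition of unity $\{\varphi_{c,\varrho}\}$ on $\He^{N} \setminus Y_{s}$ with $|\nabla^{j}\varphi_{c,\varrho}| \lesssim \varrho^{-j}$. Let $p_{y(c)}(s)$ be the first point of $Y_{s}$ nearest to $c$, in some fixed ordering of $X$, and define
\begin{displaymath} H_{s} := \sum_{(c,\varrho) \text{ active}} \varphi_{c,\varrho}P_{y(c),\varrho,s}. \end{displaymath}
By (G3), we have $H_{s} = P_{x,r_{0},s}$ near $p_{x}(s)$, in a ball whose radius does not depend on $s$. So $H_{s}$ extends smoothly to $\He^{N}$, is Borel in $s$, and has locally bounded derivatives of all orders. Let $F_{s}$ be the flow of $V_{H_{s}}$. By (G1), it moves $Y_{s}$ as required.

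With $p$ and $r$ as above, let $p_{x}(s)$ be nearest to $p$, and put $P := P_{x,r,s}$. Every active pair with $p \in B(c,2\varrho)$ satisfies $d(p_{x}(s),p_{y(c)}(s)) \leq r + 13\varrho \leq 10r$. Therefore (G2) and \eqref{poly} give
\begin{equation}\label{whitney} |\nabla^{j}(H_{s} - P)(p)| \lesssim \kappa(x,r,s)r^{2 - j}, \qquad j \in \{0,1,2\}. \end{equation}

Now let $p = F_{s}(q)$. By the chain rule, $M(s) := D_{h}F_{s}(q)$ solves $\dot{M} = SM$, where $S$ is the horizontal derivative of $v_{H_{s}}$ at $p$. By \eqref{whitney}, we have $S = aI + U + O(\kappa)$ with $U$ skew-symmetric. This proves the estimate for the first term in \eqref{rates}.

For the second term, write $(z,t) := p_{x}(s)^{-1} \cdot p$, so that $r = \max\{|z|,\sqrt{|t|}\}$. The point $p_{x}(s)$ moves with velocity $V_{P}$, and $p$ moves with velocity $V_{P} + V_{H_{s} - P}$. The field $V_{P}$, acting on both points, changes $\log |z|$ and $\log \sqrt{|t|}$ at the rate $a$. By \eqref{whitney}, the extra velocity of $p$ contributes $O(\kappa r)$ to $\dot{z}$ and $O(\kappa r^{2})$ to $\dot{t}$. Hence $\partial_{s}\log r = a + O(\kappa)$ almost everywhere. Since $a$ and $\kappa$ are bounded, this also shows that no trajectory escapes to infinity, so the flow is globally defined. \end{proof}

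\begin{remark}\label{euclidGluing} The proposition holds in $\R^{N}$, with vector fields in place of Hamiltonians. One takes $P_{x,r,s}$ to be fields $p \mapsto w + Up + ap$ with $U$ skew-symmetric, and replaces $r^{2}$ by $r$ in (G2). The glued field $V_{s} := \sum \varphi_{c,\varrho}P_{y(c),\varrho,s}$ satisfies $|V_{s} - P| \lesssim \kappa r$ and $|DV_{s} - DP| \lesssim \kappa$ at $p$. This gives \eqref{rates}, with $DF_{s}$ in place of $D_{h}F_{s}$. \end{remark}

\section{Slow pairs}\label{s:slow}

If $g$ is an injective map from a set $X$ to a metric space, write $d_{g}(x,y) := d(g(x),g(y))$.

\begin{definition} Two such maps form an \emph{$(\epsilon,B)$-slow pair} $(g,h)$ if the function $k := \log(d_{h}/d_{g})$ satisfies
\begin{displaymath} |k(x,y) - k(x,z)| \leq B + \epsilon\left|\log \frac{d_{g}(x,y)}{d_{g}(x,z)}\right|, \qquad y,z \neq x. \end{displaymath}
\end{definition}

It will be essential that the threshold for $\epsilon$ in the next proposition does not depend on $B$.

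\begin{proposition}\label{klee} For every $N \geq 1$ there is $\epsilon(N) > 0$ such that the following holds. Let $N = n_{1} + n_{2}$, and write the points of $\He^{N}$ as $(\zeta,\xi,\eta,t)$, where $(\zeta,t) \in \He^{n_{1}}$ and $\xi,\eta \in \R^{n_{2}}$. Let $X$ be a finite set with at least two points. Let $g \colon X \to \He^{n_{1}}$ and $h \colon X \to \R^{n_{2}}$ form an $(\epsilon,B)$-slow pair with $\epsilon \leq \epsilon(N)$. Then there is a homeomorphism $F$ of $\He^{N}$ which is $K(B,N)$-adapted to $g(X)$ and satisfies
\begin{displaymath} F(g(x)) = (0,h(x),0,0), \qquad x \in X. \end{displaymath}
\end{proposition}

\begin{proof} In this proof, constants depend only on $N$, unless a subscript $B$ is shown. Write $g(x) = (\zeta_{x},t_{x})$, fix $s_{0} < s_{1}$, and consider the motion
\begin{displaymath} p_{x}(s) := (\zeta_{x},e^{s}h(x),0,t_{x}), \qquad s \in [s_{0},s_{1}]. \end{displaymath}
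The distance $d_{s}(x,y) := d(p_{x}(s),p_{y}(s))$ lies between $\max\{d_{g},e^{s}d_{h}\}$ and $\sqrt{2}$ times this quantity. Also $|\partial_{s}\log d_{s}| \leq 1$. We often drop $s$ from the notation $p_{x}(s)$.

\medskip
\emph{Step 1: two similarities.} The motion is generated by $Q := \xi \cdot \eta$, whose flow is $(\zeta,e^{s}\xi,e^{-s}\eta,t)$. This is not a similarity. Consider instead the similarity Hamiltonians
\begin{displaymath} P_{x}^{0} := e^{s}h(x) \cdot \eta \quad \text{and} \quad P_{x}^{1} := 2(t - t_{x}) - \omega(\zeta_{x},\zeta). \end{displaymath}
The first generates a left translation, and the second generates the dilations centred at $g(x)$. Their rates are $0$ and $1$, and both satisfy (G1). Direct computation gives
\begin{displaymath} Q(p) - P_{x}^{0}(p) = (\xi - e^{s}h(x)) \cdot \eta \quad \text{and} \quad P_{x}^{1}(p) - P_{x}^{0}(p) = 2t(p_{x}^{-1} \cdot p), \end{displaymath}
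so
\begin{equation}\label{crude} |P_{x}^{i}(p) - Q(p)| \leq 3d(p,p_{x})^{2}, \qquad i \in \{0,1\}. \end{equation}
Moreover, $P_{x}^{1} - P_{y}^{1} = 2t(g(x)^{-1} \cdot g(y)) + \omega(\zeta_{y} - \zeta_{x},\zeta - \zeta_{x})$. So, if $d_{s}(x,y) \leq 10r$, then on $B(p_{x},r)$ we have
\begin{equation}\label{fine} |P_{x}^{0} - P_{y}^{0}| \leq e^{s}d_{h}(x,y)r \quad \text{and} \quad |P_{x}^{1} - P_{y}^{1}| \leq 21d_{g}(x,y)r. \end{equation}

\medskip
\emph{Step 2: a potential.} We need a function which tells, at each location and scale, which of the two similarities to use. Since $\log d_{s} = \log d_{g} + \max\{0,s + k\} + O(1)$, slowness with $\epsilon \leq \tfrac{1}{2}$ implies
\begin{equation}\label{slowS} |k(x,y) - k(x,z)| \leq 2B + 1 + 2\epsilon\left|\log \frac{d_{s}(x,y)}{d_{s}(x,z)}\right|. \end{equation}
Take two pairs $x \neq y$ and $x' \neq y'$. Choose $v \in \{x,y\}$ and $v' \in \{x',y'\}$ so that $R := d_{s}(v,v')$ is as large as possible. Then $2R \geq \max\{d_{s}(x,y),d_{s}(x',y')\}$. Comparing both pairs with $(v,v')$ by means of \eqref{slowS}, we get
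\begin{equation}\label{twoPairs} |k(x,y) - k(x',y')| \leq C_{B} + 2\epsilon\log \frac{R^{2}}{d_{s}(x,y)d_{s}(x',y')}. \end{equation}
For $q \in \He^{N}$ and $r > 0$, define
\begin{equation}\label{potential} u_{s}(q,r) := s + \min_{x \neq y} \left\{k(x,y) + 2\epsilon\log \frac{[d_{cc}(q,p_{x}) + r + d_{s}(x,y)]^{2}}{r\,d_{s}(x,y)}\right\}. \end{equation}
The logarithm here is modelled on the hyperbolic cone metric of Bonk and Schramm \cite{BS}. If $\epsilon$ is small enough, then
\begin{equation}\label{osc} |u_{s}(q,r) - u_{s}(q',r')| \leq 1 \quad \text{whenever } d(q,q') \leq 10r \text{ and } r/20 \leq r' \leq r. \end{equation}

Suppose that $0 < d_{s}(x,y) \leq 10r$, and put $u := u_{s}(p_{x},r)$. We claim that
\begin{equation}\label{uk} |s + k(x,y) - u| \leq C_{B} + 2\epsilon\log \frac{r}{d_{s}(x,y)}. \end{equation}
The upper bound for $u$ follows by testing \eqref{potential} with the pair $(x,y)$. For the lower bound, apply \eqref{twoPairs} to $(x,y)$ and a pair $(x',y')$ attaining the minimum, noting that $R \lesssim d_{cc}(p_{x},p_{x'}) + r + d_{s}(x',y')$. Since $e^{s}d_{h}/d_{g} = e^{s + k}$, and both $d_{g}$ and $e^{s}d_{h}$ are at most $d_{s}$, we infer from \eqref{uk} and $2\epsilon \leq 1$ that
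\begin{equation}\label{small} e^{s}d_{h}(x,y) \lesssim_{B} e^{u}r \quad \text{and} \quad d_{g}(x,y) \lesssim_{B} e^{-u}r. \end{equation}

\medskip
\emph{Step 3: the flow.} Choose $r_{0} > 0$ with $10r_{0} < d_{s}(x,y)$ for all $x \neq y$ and $s \in [s_{0},s_{1}]$, and write $\bar{r} := \max\{r,r_{0}\}$. With $u := u_{s}(p_{x},\bar{r})$, set
\begin{displaymath} P_{x,r,s} := \begin{cases} P_{x}^{0} & \text{if } u \leq 0, \\ P_{x}^{1} & \text{if } u > 0. \end{cases} \end{displaymath}
Conditions (G1) and (G3) are clear. We claim that (G2) holds with
\begin{equation}\label{kappa} \kappa(x,r,s) := \min\{C,C_{B}e^{-|u|}\}. \end{equation}
The bound $C$ follows from \eqref{crude}, and it also takes care of the case $|u| \leq 1$. If $|u| > 1$, then by \eqref{osc} the two Hamiltonians in (G2) have the same superscript. They coincide if $y = x$. If $y \neq x$, then $\bar{r} = r$, and the claim follows from \eqref{fine} and \eqref{small}.

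Let $F_{s}$ be the flow given by Proposition \ref{gluing}. Since $|a| + \kappa \lesssim 1$, estimate \eqref{rates} shows that $F_{s'} \circ F_{s}^{-1}$ is $e^{C|s' - s|}$-bilipschitz in the metric $d_{cc}$. Here $C$ does not depend on $B$. Fix $q \notin Y_{s_{0}}$, let $r(s)$ be as in the proposition, and put
\begin{displaymath} U(s) := u_{s}(F_{s}(q),\bar{r}(s)). \end{displaymath}
The logarithms of $d_{cc}(F_{s}(q),p_{x}(s))$, $\bar{r}(s)$, and $d_{s}(x,y)$ are all $C$-Lipschitz functions of $s$. So, by \eqref{potential},
\begin{displaymath} U'(s) \geq 1 - C\epsilon \geq \tfrac{1}{2} \quad \text{for almost every } s, \end{displaymath}
provided that $\epsilon \leq \epsilon(N)$. This is the statement that the front outruns the trajectory. Together with \eqref{osc} and \eqref{kappa}, it shows that the right hand side of \eqref{rates} is $\lesssim_{B} e^{-|U(s)|}$, and that
\begin{displaymath} \int_{s_{0}}^{s_{1}} e^{-|U(s)|} \, ds \leq 4. \end{displaymath}
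Integrating the difference of the two derivatives in \eqref{rates}, we conclude that
\begin{displaymath} |D_{h}F_{s_{1}}(q)w| \sim_{B} \frac{r(s_{1})}{r(s_{0})}|w|, \qquad w \in \R^{2N}. \end{displaymath}
Thus $F_{s_{1}}$ has bounded dilatation outside a finite set, and hence everywhere by continuity. It is therefore $K(B,N)$-adapted to $Y_{s_{0}}$.

\medskip
\emph{Step 4: the limit.} The map $\delta_{e^{-s_{1}}} \circ F_{s_{1}}$ is also $K(B,N)$-adapted to $Y_{s_{0}}$, and it sends
\begin{displaymath} (\zeta_{x},e^{s_{0}}h(x),0,t_{x}) \quad \text{to} \quad (e^{-s_{1}}\zeta_{x},h(x),0,e^{-2s_{1}}t_{x}). \end{displaymath}
Let $s_{0} \to -\infty$ and $s_{1} \to \infty$, and apply Lemma \ref{compact}. \end{proof}

\begin{remark}\label{euclidKlee} If $g \colon X \to \R^{n_{1}}$ and $h \colon X \to \R^{n_{2}}$ form an $(\epsilon(N),B)$-slow pair, $N = n_{1} + n_{2} \geq 2$, then there is a $K(B,N)$-quasiconformal map of $\R^{N}$ taking $(g(x),0)$ to $(0,h(x))$. To see this, write $p = (\zeta,\xi)$ and $p_{x} = (g(x),e^{s}h(x))$, and use Remark \ref{euclidGluing} with the vector fields
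\begin{displaymath} Q(p) := (0,\xi), \qquad P_{x}^{0}(p) := (0,e^{s}h(x)), \qquad P_{x}^{1}(p) := p - (g(x),0). \end{displaymath}
Then $|P_{x}^{i}(p) - Q(p)| \leq 2|p - p_{x}|$, $|P_{x}^{0} - P_{y}^{0}| = e^{s}d_{h}(x,y)$, and $|P_{x}^{1} - P_{y}^{1}| = d_{g}(x,y)$. These replace \eqref{crude} and \eqref{fine}. Steps 2--4 are unchanged, with the Euclidean metric in place of $d$ and $d_{cc}$. \end{remark}

\section{Reduction to the construction of chains}\label{s:reduction}

A general power quasisymmetric map does not form a slow pair with the identity. The next proposition, proved in Section \ref{s:chains}, bridges the gap. Its main point is that the target dimension depends only on $m$.

\begin{proposition}\label{chain} Let $X \subset \R^{m}$ be a finite set with at least two points, let $g \colon X \to \R^{m}$ be $(A,\alpha)$-quasisymmetric, and let $\epsilon > 0$. Put $M := 4m(m + 1)$. Then there are injective maps $h_{0},\ldots,h_{J} \colon X \to \R^{M}$ such that
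\begin{displaymath} (\id,h_{0}), \quad (h_{0},h_{1}), \quad \ldots, \quad (h_{J - 1},h_{J}), \quad (g,h_{J}) \end{displaymath}
are $(\epsilon,B)$-slow pairs. The numbers $J$ and $B$ depend only on $A,\alpha,m,\epsilon$. \end{proposition}

In the proofs below we may assume that $E$ has at least two points.

\begin{proof}[Proof of Theorem \ref{euclid}] Take $m = n$ and $N = 2M$. Let $X \subset E$ be finite, and apply Proposition \ref{chain} to $f|_{X}$ with $\epsilon = \epsilon(N)$. By Remark \ref{euclidKlee}, followed by the isometry exchanging the two factors of $\R^{M} \times \R^{M}$, each slow pair in the chain is related by a quasiconformal map of $\R^{N}$. Composing these maps and their inverses extends $f|_{X}$, with dilatation bounded in terms of $A,\alpha,n$. Now let $X$ increase to a dense subset of $E$, and apply Lemma \ref{compact}. \end{proof}

To enter Euclidean space from the Heisenberg group, we use the following form of Assouad's theorem. As in Proposition \ref{chain}, what matters is that the dimension does not depend on $\epsilon$.

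\begin{thm}[Naor--Neiman \cite{NN}]\label{nn} For every $K \geq 2$ there is $m \lesssim \log K$ such that, for all $\epsilon \in (0,\tfrac{1}{2})$ and all $K$-doubling metric spaces $(Z,d)$, the space $(Z,d^{1 - \epsilon})$ has a bilipschitz embedding in $\R^{m}$. The distortion depends only on $K$ and $\epsilon$. \end{thm}

\begin{proof}[Proof of Theorem \ref{main}] By a volume count, the doubling constant of $\He^{n + 1}$ is at most $C^{n}$. Let $m \lesssim n$ be the dimension given by Theorem \ref{nn}, increased if necessary so that $m \geq n + 1$. Put $M := 4m(m + 1)$, $N := 2M$, and $\epsilon := \min\{\epsilon(N),\tfrac{1}{4}\}$. Fix $\psi \colon \He^{n + 1} \to \R^{m}$ with
\begin{displaymath} |\psi(p) - \psi(q)| \sim_{n} d(p,q)^{1 - \epsilon}. \end{displaymath}

We first prove that every $(A,\alpha)$-quasisymmetric map $f \colon E \to \He^{n + 1}$, $E \subset \He^{n + 1}$, extends to a homeomorphism $F$ of $\He^{N}$ which is $K(A,\alpha,n)$-adapted to $E$. This contains part (b).

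Let $X \subset E$ be finite. On $X$, the pairs $(\id,\psi)$ and $(f,\psi \circ f)$ are $(\epsilon,C_{n})$-slow. The map $\psi \circ f \circ \psi^{-1}$ is power quasisymmetric on $\psi(X) \subset \R^{m}$, with constants depending on $A,\alpha,n$. So Proposition \ref{chain} joins $\psi|_{X}$ to $\psi \circ f|_{X}$ by slow pairs with values in $\R^{M}$. Altogether, $\id|_{X}$ is joined to $f|_{X}$ by a bounded number of slow pairs $(g,h)$, where $g$ maps to $\He^{M}$ and $h$ maps to $\R^{M} \subset \He^{M}$.

For each of these pairs, apply Proposition \ref{klee} with $n_{1} = n_{2} = M$, followed by the isometry of $\He^{2M}$ which exchanges the two blocks of horizontal coordinates. This gives a homeomorphism adapted to $g(X)$ and taking $g$ to $h$. Composing these maps and their inverses, we extend $f|_{X}$ to a homeomorphism which is $K(A,\alpha,n)$-adapted to $X$. Letting $X$ increase to a dense subset of $E$, Lemma \ref{compact} produces $F$.

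We turn to part (a), where we may assume that $E \subset \He^{n}$ is closed. Let $\ell_{\sigma} \in \He^{n + 1}$, $\sigma \in \R$, be the point with $\xi_{n + 1} = \sigma$ and all the other coordinates zero. Define
\begin{displaymath} E' := \{p \cdot \ell_{\sigma} : p \in E, \, \sigma \in \R\} \quad \text{and} \quad f'(p \cdot \ell_{\sigma}) := f(p) \cdot \ell_{\sigma}. \end{displaymath}
Since $d(p \cdot \ell_{\sigma},p' \cdot \ell_{\sigma'}) \sim d(p,p') + |\sigma - \sigma'|$, the map $f'$ is bilipschitz. Let $F$ be an extension of $f'$ adapted to $E'$. Given $x \in E'$ and $q \neq x$, there is $y \in E'$ with $d(x,y) = d(x,q)$, because $E'$ is a union of horizontal lines. By quasisymmetry,
\begin{displaymath} d(F(x),F(q)) \lesssim_{L,n} d(f'(x),f'(y)) \lesssim_{L} d(x,q). \end{displaymath}
This bounds the pointwise Lipschitz constant of $F$ on $E'$. It also gives $\dist(F(q),F(E')) \lesssim_{L,n} \dist(q,E')$, so adaptedness bounds the pointwise Lipschitz constant outside $E'$. As $d_{cc}$ is geodesic, $F$ is Lipschitz. The same argument applies to $F^{-1}$. \end{proof}

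\section{Constructing the chains}\label{s:chains}

This section proves Proposition \ref{chain}. By scaling, we may assume that $\diam X \leq 1$. Write $g_{0} := \id$, $g_{1} := g$, and $d_{i} := d_{g_{i}}$. Implicit constants depend only on $A,\alpha,m$.

The plan is to divide the scales into long blocks. Inside each block we use a convex combination of the two metrics $d_{0}$ and $d_{1}$, both normalised at the top of the block. The pieces are given weights which gain a large factor $\ell$ from one block to the next. Thanks to this gain, two copies of a fixed Euclidean space accommodate all the blocks. If the blocks are long enough, the gain is slow.

\subsection{Scale functions}

\begin{lemma}\label{scale} For $i \in \{0,1\}$, there is $\rho_{i} \colon X \times (0,\infty) \to (0,\infty)$ such that
\begin{itemize}
\item[($\rho_{1}$)] $\rho_{i}(x,|x - y|) \sim d_{i}(x,y)$ for $x \neq y$,
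\item[($\rho_{2}$)] $(r/R)^{\alpha} \lesssim \rho_{i}(x,r)/\rho_{i}(x,R) \lesssim (r/R)^{1/\alpha}$ for $r \leq R$,
\item[($\rho_{3}$)] $|\log \rho_{i}(x,r) - \log \rho_{i}(y,r)| \leq \alpha|x - y|/r$.
\end{itemize}
\end{lemma}

\begin{proof} Take $\rho_{0}(x,r) := r$. For $i = 1$, let $\nu(\sigma) := \min\{\sigma^{\alpha},\sigma^{1/\alpha}\}$ and
\begin{displaymath} \rho(x,r) := \max_{y \neq x} d_{1}(x,y)\,\nu\left(\frac{r}{|x - y|}\right). \end{displaymath}
This function satisfies ($\rho_{1}$) by \eqref{qs}. It satisfies ($\rho_{2}$) because every term in the maximum does.

We claim that $\rho(x,r) \lesssim \rho(x',r)$ if $0 < \delta := |x - x'| \leq r$. If $|x - y| \geq 2\delta$, then $|x' - y| \sim |x - y|$ and $d_{1}(x',y) \sim d_{1}(x,y)$, so the term of $y$ is $\lesssim \rho(x',r)$. If $|x - y| < 2\delta$, then by \eqref{qs} the term of $y$ is
\begin{displaymath} \lesssim d_{1}(x,x')\left(\frac{|x - y|}{\delta}\right)^{1/\alpha}\left(\frac{r}{|x - y|}\right)^{1/\alpha} = d_{1}(x,x')\left(\frac{r}{\delta}\right)^{1/\alpha} \leq \rho(x',r). \end{displaymath}
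This proves the claim. Using ($\rho_{2}$) when $r < \delta$, we obtain
\begin{displaymath} |\log \rho(x,r) - \log \rho(x',r)| \leq C + \alpha|x - x'|/r \end{displaymath}
for all $x,x',r$. Consequently
\begin{displaymath} \log \rho_{1}(x,r) := \min_{x' \in X} \{\log \rho(x',r) + \alpha|x - x'|/r\} \end{displaymath}
satisfies ($\rho_{3}$), and differs from $\log \rho(x,r)$ by a bounded amount. \end{proof}

\subsection{Cut-off functions} Fix $s \in [0,1]$, and put $\theta_{0} := 1 - s$ and $\theta_{1} := s$. Choose the labels $\{i,j\} = \{0,1\}$ so that $\theta_{i} \geq \tfrac{1}{2}$. All our functions will be made Lipschitz with respect to $d_{i}$.

For every $r > 0$ there are $m + 1$ families $\calQ_{0}(r),\ldots,\calQ_{m}(r)$ of non-empty subsets of $X$, of diameter $\lesssim r$, with two properties. First, distinct sets in the same family are at distance at least $3r$. Second, every subset of $X$ of diameter at most $r$ lies in a set of some family. Indeed, for $0 \leq \nu \leq m$, take the cubical grid of side $5(m + 1)r$, translate it by $5\nu r(1,\ldots,1)$, delete the open $\tfrac{3}{2}r$-neighbourhood of its walls, and intersect the remaining cubes with $X$. Each coordinate of a set of diameter at most $r$ rules out at most one grid.

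For each such set $Q$, pick $x_{Q} \in Q$. By Lemma \ref{scale}, the $d_{i}$-distance from $Q$ to $\{x \in X : \dist(x,Q) \geq r\}$ is $\gtrsim \rho_{i}(x_{Q},r)$. So there is $\varphi_{Q} \colon X \to [0,1]$ which equals $1$ on $Q$, vanishes where $\dist(x,Q) \geq r$, and satisfies
\begin{equation}\label{cutoff} |\varphi_{Q}(x) - \varphi_{Q}(y)| \lesssim \frac{d_{i}(x,y)}{\rho_{i}(x_{Q},r)}. \end{equation}

We use these functions to smooth $g_{j}$ below the scale $r$. For a small constant $c > 0$, let
\begin{displaymath} \tilde{g}_{r} := \frac{\sum_{Q} \varphi_{Q}\,g_{j}(x_{Q})}{\sum_{Q} \varphi_{Q}}, \end{displaymath}
where $Q$ runs over all the families at scale $cr$. At each point the denominator is at least $1$, and at most $m + 1$ terms are non-zero. By Lemma \ref{scale},
\begin{equation}\label{approx} |\tilde{g}_{r}(x) - g_{j}(x)| \lesssim c^{1/\alpha}\rho_{j}(x,r). \end{equation}
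Fix $c = c(A,\alpha,m)$ so small that this implies the first inequality below. The second one follows from \eqref{cutoff}, after subtracting $g_{j}(x)$ from all the values $g_{j}(x_{Q})$.
\begin{align}
|\tilde{g}_{r}(x) - \tilde{g}_{r}(y)| &\geq \tfrac{1}{2}d_{j}(x,y) && \text{if } |x - y| > r, \label{far}\\
|\tilde{g}_{r}(x) - \tilde{g}_{r}(y)| &\lesssim \rho_{j}(x,r)\frac{d_{i}(x,y)}{\rho_{i}(x,r)} && \text{if } |x - y| \leq r. \label{near}
\end{align}

\subsection{Weights and blocks} Let $\ell \geq 4$ and $\lambda \geq 2$ be large constants, to be chosen in this order, independently of $s$. Implicit constants do not depend on them. Put $r_{k} := \lambda^{-k}$ for $k \geq 0$. Define weights $w_{k} = w_{k}^{s}$ by $w_{0} := 1$ and
\begin{equation}\label{weights} \frac{w_{k + 1}(x)}{w_{k}(x)} := \ell\left(\theta_{0}\frac{\rho_{0}(x,r_{k + 1})}{\rho_{0}(x,r_{k})} + \theta_{1}\frac{\rho_{1}(x,r_{k + 1})}{\rho_{1}(x,r_{k})}\right). \end{equation}
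By ($\rho_{3}$), the logarithm of this ratio is $2\alpha/r_{k + 1}$-Lipschitz in $x$. Summing a geometric series, we find that $\log w_{k}$ is $4\alpha/r_{k}$-Lipschitz. So $w_{k}(x) \sim w_{k}(y)$ when $|x - y| \lesssim r_{k}$. By ($\rho_{2}$),
\begin{equation}\label{decay} \ell\lambda^{-\alpha} \lesssim \frac{w_{k + 1}}{w_{k}} \lesssim \ell\lambda^{-1/\alpha}. \end{equation}
We take $\lambda$ so large that $w_{k + 1} \leq w_{k}/2$. Finally, since $\theta_{i} \geq \tfrac{1}{2}$,
\begin{equation}\label{gain} \gamma_{k}(x) := \frac{w_{k}(x)}{\rho_{i}(x,r_{k})} \quad \text{satisfies} \quad \gamma_{k + 1} \geq \tfrac{\ell}{2}\gamma_{k}. \end{equation}

For $Q \in \calQ_{\nu}(r_{k})$, define $v_{Q} \colon X \to \R^{2m}$ by
\begin{displaymath} v_{Q}(x) := w_{k}(x_{Q})\varphi_{Q}(x)\left(\frac{g_{i}(x) - g_{i}(x_{Q})}{\rho_{i}(x_{Q},r_{k})}, \ \theta_{j}\frac{\tilde{g}_{r_{k + 1}}(x) - g_{j}(x_{Q})}{\rho_{j}(x_{Q},r_{k})}\right). \end{displaymath}
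Let $u_{k} \colon X \to (\R^{2m})^{m + 1}$ be the map whose component number $\nu$ is the sum of the maps $v_{Q}$ with $Q \in \calQ_{\nu}(r_{k})$.

\begin{lemma}\label{blocks} The maps $u_{k}$ have the following properties.
\begin{itemize}
\item[(U1)] $|u_{k}(x)| \lesssim w_{k}(x)$.
\item[(U2)] If $r_{k + 1} < |x - y| \leq r_{k}$, then
\begin{displaymath} |u_{k}(x) - u_{k}(y)| \gtrsim \gamma_{k}(x)d_{i}(x,y) + \ell^{-1}[w_{k + 1}(x) + w_{k + 1}(y)]. \end{displaymath}
\item[(U3)] If $|x - y| \leq r_{k + 1}$, then $|u_{k}(x) - u_{k}(y)| \lesssim \ell^{-1}\gamma_{k + 1}(x)d_{i}(x,y)$.
\end{itemize}
\end{lemma}

\begin{proof} If $|x - x_{Q}| \lesssim r_{k}$, then the vector in brackets in the definition of $v_{Q}(x)$ has length $\lesssim 1$, by Lemma \ref{scale} and \eqref{approx}. This gives (U1).

For (U2), choose $\nu$ and $Q \in \calQ_{\nu}(r_{k})$ with $x,y \in Q$. At both points $\varphi_{Q} = 1$, and the other cut-off functions of the same family vanish. So, by \eqref{far},
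\begin{displaymath} |u_{k}(x) - u_{k}(y)| \gtrsim w_{k}(x)\left(\frac{d_{i}(x,y)}{\rho_{i}(x,r_{k})} + \theta_{j}\frac{d_{j}(x,y)}{\rho_{j}(x,r_{k})}\right). \end{displaymath}
The first term on the right is $\gamma_{k}(x)d_{i}(x,y)$. Since $d_{i}(x,y) \gtrsim \rho_{i}(x,r_{k + 1})$, and likewise for $j$, the right hand side is also $\gtrsim w_{k + 1}(x)/\ell$ by \eqref{weights}. The same argument applies with $x$ and $y$ exchanged.

For (U3), at most $2(m + 1)$ of the maps $v_{Q}$ are non-zero at $x$ or $y$. By \eqref{cutoff} and \eqref{near},
\begin{displaymath} |u_{k}(x) - u_{k}(y)| \lesssim w_{k}(x)d_{i}(x,y)\left(\frac{1}{\rho_{i}(x,r_{k})} + \frac{\theta_{j}\,\rho_{j}(x,r_{k + 1})}{\rho_{j}(x,r_{k})\rho_{i}(x,r_{k + 1})}\right). \end{displaymath}
By \eqref{weights} and $\theta_{i} \geq \tfrac{1}{2}$, the right hand side is at most $2\ell^{-1}\gamma_{k + 1}(x)d_{i}(x,y)$. \end{proof}

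\subsection{The embeddings} Define
\begin{displaymath} \psi_{s} := \Big(\sum_{k \text{ even}} u_{k}, \ \sum_{k \text{ odd}} u_{k}\Big) \colon X \to \R^{4m(m + 1)} = \R^{M}. \end{displaymath}
The series converge by (U1). Say that a pair $x \neq y$ has \emph{level} $k$ if $r_{k + 1} < |x - y| \leq r_{k}$. For such a pair, (U3) and \eqref{gain} give
\begin{equation}\label{coarse} \sum_{l < k} |u_{l}(x) - u_{l}(y)| \lesssim \ell^{-1}\gamma_{k}(x)d_{i}(x,y), \end{equation}
while (U1) and \eqref{decay} give
\begin{equation}\label{tail} \sum_{l \geq k + 2} |u_{l}(x) - u_{l}(y)| \lesssim \ell\lambda^{-1/\alpha}[w_{k + 1}(x) + w_{k + 1}(y)]. \end{equation}
Compare these with (U2). Choose first $\ell$, and then $\lambda$, so large that each of \eqref{coarse} and \eqref{tail} is at most $\tfrac{1}{4}|u_{k}(x) - u_{k}(y)|$. We also require that
\begin{equation}\label{lambda} \alpha\log \ell \leq \epsilon\log \lambda. \end{equation}
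The component of $\psi_{s}$ containing $u_{k}$ does not contain $u_{k + 1}$. Hence
\begin{displaymath} |\psi_{s}(x) - \psi_{s}(y)| \geq \tfrac{1}{2}|u_{k}(x) - u_{k}(y)| \gtrsim \lambda^{-\alpha}w_{k}(x). \end{displaymath}
In the other direction, \eqref{coarse}, (U1), and $d_{i}(x,y) \lesssim \rho_{i}(x,r_{k})$ give $|\psi_{s}(x) - \psi_{s}(y)| \lesssim w_{k}(x)$. From now on, constants may depend on $\lambda$ as well. We have shown that
\begin{equation}\label{metric} \log d_{\psi_{s}}(x,y) = \log w_{k}^{s}(x) + O(1) \quad \text{for pairs of level } k. \end{equation}

It remains to check slowness. Let $(x,y)$ and $(x,z)$ be pairs whose levels differ by $\Delta \geq 0$. Since the weights decrease at least by a factor of $2$ per level,
\begin{displaymath} \left|\log \frac{d_{\psi_{s}}(x,y)}{d_{\psi_{s}}(x,z)}\right| \geq \Delta\log 2 - C. \end{displaymath}
The logarithm of the ratio \eqref{weights} is a $C$-Lipschitz function of $s$, by ($\rho_{2}$). So, by \eqref{metric}, the values of $\log(d_{\psi_{s'}}/d_{\psi_{s}})$ at the two pairs differ by at most $C + C|s - s'|\Delta$. It follows that $(\psi_{s},\psi_{s'})$ is $(\epsilon,C)$-slow if $|s - s'| \leq 1/J$, where $J = J(A,\alpha,m,\epsilon)$ is large enough.

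Finally, let $s \in \{0,1\}$. Then \eqref{weights} telescopes to $w_{k}^{s}(x) = \ell^{k}\rho_{s}(x,r_{k})/\rho_{s}(x,1)$. Therefore
\begin{displaymath} \log \frac{d_{\psi_{s}}(x,y)}{d_{s}(x,y)} = k\log \ell - \log \rho_{s}(x,1) + O(1) \end{displaymath}
for pairs of level $k$. The values at $(x,y)$ and $(x,z)$ differ by at most $\Delta\log \ell + C$. On the other hand, ($\rho_{1}$) and ($\rho_{2}$) give
\begin{displaymath} \left|\log \frac{d_{s}(x,y)}{d_{s}(x,z)}\right| \geq \frac{\Delta\log \lambda}{\alpha} - C. \end{displaymath}
By \eqref{lambda}, the pair $(g_{s},\psi_{s})$ is $(\epsilon,C)$-slow. Taking $h_{l} := \psi_{l/J}$, $0 \leq l \leq J$, completes the proof of Proposition \ref{chain}, and hence of Theorems \ref{main} and \ref{euclid}.

\section{The vertical axis}\label{s:axis}

We will move the axis onto a snowflake curve in the horizontal plane $\C = \R^{2} \subset \He^{n}$, and then straighten the curve with the following lemma.

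\begin{lemma}\label{plane} Let $n \geq 2$. Every orientation preserving quasiconformal map $G \colon \C \to \C$ fixing $0$ and $1$ extends to a quasiconformal homeomorphism of $\He^{n}$. \end{lemma}

\begin{proof} Constants here depend on $n$ and the dilatation of $G$. Let $\mu$ be the Beltrami coefficient of $G$, and let $G_{\sigma}$ be the quasiconformal map with coefficient $\sigma\mu$ which fixes $0$ and $1$. By \cite{AB}, for $\sigma$ in a disc centred at $0$ of radius larger than $1$, these maps are uniformly quasisymmetric and depend holomorphically on $\sigma$. For $s \in [0,1]$, let $b := (\partial_{s}G_{s}) \circ G_{s}^{-1}$. For $w_{0} \in \C$ and $r > 0$, put
\begin{displaymath} \beta := \frac{b(w_{0} + r) - b(w_{0})}{r} \quad \text{and} \quad \Lambda_{w_{0},r}(w) := b(w_{0}) + \beta(w - w_{0}). \end{displaymath}
Write $T_{\sigma} := G_{\sigma} \circ G_{s}^{-1}$. If $|w - w_{0}| \leq 20r$, then the holomorphic function
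\begin{displaymath} \sigma \mapsto \frac{T_{\sigma}(w) - T_{\sigma}(w_{0})}{T_{\sigma}(w_{0} + r) - T_{\sigma}(w_{0})} \end{displaymath}
is bounded. Cauchy's estimate at $\sigma = s$ gives $|b(w) - \Lambda_{w_{0},r}(w)| \lesssim r$. Consequently, if $|w_{0} - w_{0}'| \leq 10r$ and $r/20 \leq r' \leq r$, then the two affine functions $\Lambda_{w_{0},r}$ and $\Lambda_{w_{0}',r'}$ differ by $\lesssim r$ at $w_{0}'$, and their slopes differ by $\lesssim 1$.

Let $\xi',\eta' \in \R^{2}$ consist of the first two coordinates of $\xi,\eta$. To an affine function $\Lambda$ with slope $\beta$, associate
\begin{displaymath} P := \Lambda(\xi') \cdot \eta' + (\operatorname{Re} \beta)(2t - \xi' \cdot \eta'). \end{displaymath}
This is a similarity Hamiltonian, and its field restricts to $\Lambda$ on $\C$. On $B(w_{0},r)$ we have $|\eta'| \leq r$ and $|2t - \xi' \cdot \eta'| \leq 3r^{2}$.

Now let $X \subset \C$ be finite and $p_{x}(s) := G_{s}(x)$. Let $P_{x,r,s}$ be the Hamiltonian of $\Lambda_{p_{x}(s),\bar{r}}$, where $\bar{r} := \min\{\max\{r,r_{0}\},1/r_{0}\}$. Choose $r_{0}$ so small that all the distances in the sets $G_{s}(X)$ lie strictly between $10r_{0}$ and $1/r_{0}$. The estimates above give (G1)--(G3) with $\kappa \lesssim 1$. By \eqref{rates}, the resulting map $F_{1}$ has bounded dilatation, and it extends $G|_{X}$. Apply Lemma \ref{compact}. \end{proof}

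\begin{proof}[Proof of Theorem \ref{axis}] Choose $\beta \in (\tfrac{1}{2},1)$ with $2\beta - 1 \leq \epsilon(n)$. There is a von Koch curve $h \colon \R \to \C$ with
\begin{displaymath} |h(t) - h(t')| \sim_{\beta} |t - t'|^{\beta}, \end{displaymath}
see \cite{As}. We normalise it so that $h(0) = 0$ and $h(1) = 1$. Let $g \colon \R \to \He^{0}$ be the identity. Then $d_{g}(t,t') = |t - t'|^{1/2}$, so
\begin{displaymath} \log(d_{h}/d_{g}) = (2\beta - 1)\log d_{g} + O_{\beta}(1). \end{displaymath}
Thus $(g,h)$ is a slow pair. Apply Proposition \ref{klee}, with $n_{1} = 0$ and $n_{2} = n$, to finite subsets of $\R$, and then use Lemma \ref{compact}. This gives a quasiconformal map $F$ of $\He^{n}$ with $F(0,t) = h(t)$ for all $t \in \R$.

A quasisymmetric embedding $\R \to \C$ extends to a quasiconformal map of $\C$, see \cite{Tu}. So $h$ has such an extension $G$. Precomposing with complex conjugation if necessary, we may assume that $G$ preserves orientation. Let $\bar{G}$ be the extension given by Lemma \ref{plane}. Then $\bar{G}^{-1} \circ F$ maps the vertical axis onto the horizontal line $\R \subset \C$. \end{proof}

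\section{Rickman rugs in the first Heisenberg group}\label{s:rugs}

In this section the points of $\He$ are written $(x,y,t)$.

\begin{proof}[Proof of Theorem \ref{rugs}(a)] Constants depend on $L$. By continuity, $t \mapsto \tau(y,t)$ is increasing for all $y$, or decreasing for all $y$. Precomposing with the isometry $(x,y,t) \mapsto (-x,y,-t)$, we may assume that it is increasing. Then the functions
\begin{displaymath} \tau_{s}(y,t) := (1 - s)t + s\tau(y,t), \qquad s \in [0,1], \end{displaymath}
all satisfy \eqref{tau}. So the maps $\Psi_{\tau_{s}}$ are uniformly bilipschitz, and $\Psi_{\tau_{0}}$ is the inclusion of $\W$.

Put $b(y,t) := \tau(y,t) - t$. In the coordinates $(x,y,t + xy/2)$, the point $p_{w}(s) := \Psi_{\tau_{s}}(w)$, $w = (y_{0},t_{0})$, equals $(\partial_{y}\tau_{s}(w),y_{0},\tau_{s}(w))$. Its velocity is $(\partial_{y}b(w),0,b(w))$. This is also the velocity produced at $p_{w}(s)$ by the similarity Hamiltonian
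\begin{displaymath} P_{w}(x,y,t) := b(w) + \partial_{y}b(w)(y - y_{0}), \end{displaymath}
which has rate $0$. If $d(p_{w}(s),p_{w'}(s)) \leq 10r$, where $w' = (y_{0}',t_{0}')$, then $d_{\mathrm{par}}(w,w') \lesssim r$. By \eqref{tau},
\begin{displaymath} |b(w') - b(w) - \partial_{y}b(w)(y_{0}' - y_{0})| \lesssim r^{2} \quad \text{and} \quad |\partial_{y}b(w') - \partial_{y}b(w)| \lesssim r. \end{displaymath}
Hence $|P_{w} - P_{w'}| \lesssim r^{2}$ on $B(p_{w}(s),r)$. For every finite $X \subset \W$, Proposition \ref{gluing} therefore applies with $P_{w,r,s} := P_{w}$, $a = 0$, and $\kappa \lesssim 1$. By \eqref{rates}, the map $F_{1}$ is a bilipschitz extension of $\Psi_{\tau}|_{X}$, with a constant independent of $X$. The Arzel\`a--Ascoli theorem completes the proof. \end{proof}

The example for part (b) is the boundary of a conical neighbourhood of a wild horizontal ray. Like the classical examples of wild bilipschitz spheres in $\R^{3}$, it is based on the Fox--Artin arc.

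\begin{proof}[Proof of Theorem \ref{rugs}(b)] The quotient $\mathcal{M} := (\He \setminus \{0\})/\delta_{2}$ is a contact manifold diffeomorphic to $S^{2} \times S^{1}$. The positive $x$-axis $K_{0}$ descends to a Legendrian knot in $\mathcal{M}$ which generates the fundamental group.

Fox and Artin \cite[Example 1.1]{FA} constructed an arc in $S^{3}$ whose complement is not simply connected. With its endpoints placed at $0$ and $\infty$, their arc is periodic, so it may be taken to be the lift of a smooth knot generating $\pi_{1}(\mathcal{M})$. Every knot in a contact $3$-manifold is isotopic to a Legendrian knot, and any two Legendrian knots in $\mathcal{M}$ have contactomorphic neighbourhoods; see \cite[\S\S 2.5 and 3.3]{Ge}. Lifting to $\He \setminus \{0\}$, we obtain a $\delta_{2}$-invariant neighbourhood $U$ of $K_{0}$, and a contact embedding $\Phi \colon U \to \He \setminus \{0\}$ commuting with $\delta_{2}$, such that
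\begin{equation}\label{wild} \He \setminus (\Phi(K_{0}) \cup \{0\}) \quad \text{is not simply connected.} \end{equation}

Next we squeeze $S := \{x \geq 0\} \setminus \{0\}$ into $U$. Let $\mathcal{N} := ((x^{2} + y^{2})^{2} + 16t^{2})^{1/4}$ and $H := y\mathcal{N}$. The field $V_{H}$ is smooth on $\He \setminus \{0\}$, commutes with dilations, and is tangent to $K_{0}$. Its $x$-component on $\W \setminus \{0\}$ is $\mathcal{N} + y\partial_{y}\mathcal{N} > 0$. So its time one map $\phi$ preserves $K_{0}$ and sends $S$ into $\{x > 0\}$. By compactness modulo dilations, $\phi(S)$ lies in a cone $\{p : x \geq c\|p\|\}$. For large $\sigma$, the automorphism $L_{\sigma}(x,y,t) := (\sigma x,y/\sigma,t)$ maps this cone, minus the origin, into $U$.

Define $G := \Phi \circ L_{\sigma} \circ \phi$ on $S$, and $G(0) := 0$. This map is injective, commutes with $\delta_{2}$, and is a contact embedding near $S$. In particular $\|G(p)\| \sim \|p\|$. It is also bilipschitz. Indeed, by scaling it suffices to consider $p,q$ with $\|q\| \leq \|p\| \in [1,2]$. For small $d(p,q)$ we use that contactomorphisms are locally bilipschitz, and otherwise we use injectivity and compactness.

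Suppose that $G|_{\W}$ extended to a homeomorphism of $\He$. The set $G(\{x > 0\})$ is open, connected, and relatively closed in $\He \setminus G(\W)$, so it would be the image of an open half-space under that homeomorphism. Then
\begin{displaymath} Z := \He \setminus (G(\{x > 0\}) \cup \{0\}) \end{displaymath}
would be homeomorphic to a closed half-space minus a boundary point, and thus simply connected. However, $S \setminus K_{0}$ deformation retracts onto $\W \setminus \{0\}$, by shrinking the $x$-coordinate. Since $G(K_{0}) = \Phi(K_{0})$, it follows that the set in \eqref{wild} deformation retracts onto $Z$. This is a contradiction. \end{proof}

\end{document}
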